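\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\bN}{\mathbb N}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
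\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{{\rm la}}
\newcommand{\Rla}{{R{\rm la}}}
\newcommand{\Rep}{{\rm Rep}^{\rm la}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\uHom}{\underline{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\cInd}{{\rm c\text{-}Ind}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\DBZ}{\mathbb D_{\rm BZ}}
\newcommand{\DST}{\mathbb D_{\rm ST}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Emerton's condition and derived unitary completions]{Emerton's condition and derived unitary completions of locally analytic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple $p$-adic group. We prove that an admissible locally analytic representation of $G$ of compact presentation is unitary, in the derived sense, if and only if its derived Jacquet modules satisfy Emerton's inequalities. It is then recovered from its derived universal unitary completion, and completion preserves all extension groups. For $\PGL_2(\Qp)$ with $p\geq5$, this embeds these representations fully faithfully into ind-coherent sheaves, up to isogeny, on the Emerton--Gee stack. The proof is local and rests on a description of functions on $G$ near infinity. The same description shows that cuspidal representations of compact presentation are admissible, that their Bernstein--Zelevinsky and Schneider--Teitelbaum duals agree, and that their extension groups satisfy Serre duality in dimension $\dim G$.
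\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $E$ be a finite extension of $\Qp$ and let $G$ be the group of $\Qp$-points of a connected semisimple group of dimension $d$. By restriction of scalars, $G$ may be $\PGL_n(L)$ for any finite extension $L$ of $\Qp$. The $p$-adic Langlands program uses both unitary Banach representations and locally analytic representations of $G$ over $E$, and passes from the first to the second by taking locally analytic vectors. On the Galois side, the corresponding passage to $(\varphi,\Gamma)$-modules over the Robba ring is fully faithful, and its image is cut out by a condition on slopes \cite{CC,Ked}.

For representations of $G$, Emerton found a necessary condition on the slopes of Jacquet modules \cite[Lem.~4.4.2]{Em06}. Whether conditions of this kind suffice is the question behind the Breuil--Schneider conjecture \cite{BS,Hu}. For $\GL_2(\Qp)$, unitary completions can be studied with $(\varphi,\Gamma)$-modules \cite{BB}, and Colmez--Dospinescu \cite{CD} recover an admissible unitary representation of finite length from its locally analytic vectors. For other groups, invariant norms have mostly been constructed by global methods \cite{So,CEG}.

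We show that, in the derived category, Emerton's condition is sufficient for every $G$. We work with the representations \emph{of compact presentation} of Li--Su--Wu \cite[Def.~4.1]{LSW}, and more generally with \emph{prim} objects of the derived category $\Rep(G)$ of solid locally analytic representations. These include finitely generated smooth representations, locally analytic principal series of split groups, and the compactly supported coherent cohomology of Drinfeld spaces \cite[\S~4.1]{LSW}.

Let $\cU(G)$ be the bounded derived category of unitary Banach representations, defined as the category of $p$-complete complexes of smooth representations up to isogeny (Definition~\ref{defU}). A prim $V$ has a \emph{derived universal unitary completion} $\widehat V\in\cU(G)$, characterized by
\[R\Hom_{\cU(G)}(\widehat V,\Pi)\simeq R\Hom_G(V,\Pi^{\Rla}).\]
This is the derived form of the completion in \cite{Em05}. For a maximal parabolic subgroup $P=MN$, let $z$ be a central element of $M$ which contracts $N$. We say that the homology complex $H_\bullet(N,V)$ has \emph{slopes $\geq0$} if the action of $z$ extends to the Tate algebra $E\langle z\rangle$. In top degree, $z$ acts as a unit times the unnormalized Hecke operator on the invariants of a compact open subgroup of $N$, so there the condition gives Emerton's inequality.

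\begin{theorem}[Theorem~\ref{thmmain}]\label{introA}
Let $V$ be an admissible locally analytic representation of $G$ of compact presentation. The following are equivalent.
\begin{enumerate}
\item For every maximal parabolic subgroup $P=MN$, the complex $H_\bullet(N,V)$ has slopes $\geq0$.
\item The map $V\to\widehat V^{\Rla}$ is an isomorphism.
\item There is $\Pi\in\cU(G)$ with $V\simeq\Pi^{\Rla}$.
\end{enumerate}
\end{theorem}

To remove the admissibility hypothesis, we replace $H_\bullet(N,V)$ by the \emph{analytic Jacquet module} $J_P^\dagger(V)=\cD_N\otimes_NV$, where $\cD_N$ is dual to the entire functions on $N$. We call $V$ \emph{tempered} if all $J^\dagger_P(V)$ have slopes $\geq0$, and \emph{cuspidal} if they all vanish. Under the hypotheses of Theorem~\ref{introA}, being tempered is equivalent to (1). The name follows Casselman's criterion and differs from the usage for tori in \cite{EGH,RR23}.

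\begin{theorem}[Proposition~\ref{propT} and Theorem~\ref{thmmain}]\label{introB}
The inclusion of the tempered objects into $\Rep(G)$ has a left adjoint $\bT$, and $\widehat V^{\Rla}\simeq\bT(V)$ for every prim $V$. If $V,W$ are prim and $W$ is tempered, then
\[R\Hom_G(V,W)\simeq R\Hom_{\cU(G)}(\widehat V,\widehat W).\]
\end{theorem}

Emerton--Gee--Hellmann \cite{EGH} formulate separate categorical Langlands conjectures for Banach and for locally analytic representations. By Theorem~\ref{introB}, a fully faithful functor in the Banach setting yields one on tempered prim representations. Together with the theorem of Dotto--Emerton--Gee \cite{DEG}, this gives the following.

\begin{corollary}[Corollary~\ref{corLLC}]
Let $p\geq5$ and let $\mathfrak X$ be the stack of rank two \'etale $(\varphi,\Gamma)$-modules with inverse cyclotomic determinant. The tempered prim objects of $\Rep(\PGL_2(\Qp))$ embed fully faithfully into $({\rm Ind}\,D^b_{\rm coh}(\mathfrak X))_{\mathbb Q}$.
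\end{corollary}

\begin{remark}
Theorem~\ref{introA} is false for underived completions. In the notation of \cite[\S~5.1]{LSW}, the representation $\pi_c=\pi(\rho)/\pi_{\rm sm}$ is cuspidal (\S~\ref{subsecDr}). But it has no nonzero map to a unitary Banach representation, since the universal completion of $\pi(\rho)$ is irreducible \cite{CD}; see also \cite{Pei}. In general $\widehat V$ need not be admissible or lie in degree $0$, and we do not decide when $H^0(\widehat V)\neq0$. In particular, we do not prove the Breuil--Schneider conjecture.
\end{remark}

Our last result concerns the Bernstein--Zelevinsky dual $\DBZ$ and the Schneider--Teitelbaum dual $\DST$. For the representations of $\PGL_2(\Qp)$ in the Drinfeld tower, Li--Su--Wu compute both duals, using Serre duality and Colmez's correspondence, and deduce a duality of extension groups \cite[Thm.~1.8]{LSW}. This is a general property of cuspidal representations.

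\begin{theorem}[Theorem~\ref{thmcusp}]\label{introC}
Let $V$ be prim and cuspidal. Then $V$ is admissible and $\DBZ(V)\simeq\DST(V)$. If $W$ is prim or admissible, there are isomorphisms of finite-dimensional spaces
\[\Ext^i_G(V,W)^\vee\simeq\Ext^{d-i}_G(W,V).\]
\end{theorem}

Theorems~\ref{introB} and~\ref{introC} apply to the Drinfeld tower for $\PGL_2(L)$, for every $L$ (Corollary~\ref{corDr}).

All these results come from one vanishing theorem (Theorem~\ref{thmvanish}). Completion is computed by the bimodule $C_0(G)$ of continuous functions tending to zero, so we must understand the germs at infinity $C_0(G)/C_c(G)$. After filtering, they are induced from maximal parabolic subgroups. The main point is that near infinity a function which is analytic on the left is automatically analytic on the right along the opposite unipotent radical. This holds uniformly and in the derived sense (Proposition~\ref{proptransversal}). On the remaining directions the action of $N$ extends to $\cD_N$, so the germs pair with $V$ only through $J^\dagger_P(V)$.

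Theorem~\ref{introB} is modelled on Meyer's theorem for the complex Schwartz algebra \cite{Me}. Comparing two dualities through germs at infinity is the idea of Bernstein--Bezrukavnikov--Kazhdan \cite{BBK} in the smooth case. Lemma~\ref{lemHecke} adapts the construction of Hecke operators on overconvergent cohomology \cite{AS}.

\medskip
\noindent\textbf{Convention and Notation.} Let $\cO\subset E$ be the ring of integers and $\varpi$ a uniformizer. All modules are solid, and tensor products and $p$-completions are derived. A \emph{Smith lattice} is a compact torsion-free $\cO$-module; it is projective. We use the solid functional analysis of \cite[\S~3]{RR22}, and the fact that a tensor product of bounded above $p$-complete complexes is $p$-complete \cite[Prop.~2.12.10]{Mann}.

For a $p$-adic Lie group $H$, let $D(H)$ be the derived $\infty$-category of $E_\square[H]$-modules. We write $A\otimes_HB$ for the homology of $H$ in $A\otimes B$. For a stable $\cO$-linear category $\mathcal C$, let $\mathcal C_{\mathbb Q}$ be obtained by inverting $p$ on mapping complexes and splitting idempotents.

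\medskip
\noindent\textbf{Overview.} In \S~\ref{secla} we study locally analytic vectors of function spaces. In \S~\ref{secJ} we define $J_P^\dagger$ and prove that the slope condition is necessary. The vanishing theorem is proved in \S~\ref{secinfty}. We apply it to completions in \S~\ref{seccompl} and to cuspidal representations in \S~\ref{seccusp}.

\section{Locally analytic vectors of function spaces}\label{secla}
In this section, we recall the solid formalism and prove two lemmas on function spaces.

\subsection{Recollections}
The inclusion $\Rep(H)\subset D(H)$ has a right adjoint $A\mapsto A^{\Rla}=A^{\Rla(H)}$. It commutes with colimits, with restriction to open subgroups, and with tensoring by locally analytic representations. The category $\Rep(H)$ is the derived category of its heart \cite[Thm.~A, \S~3]{RR23}. For compact $H$ one has $A^{\Rla}=R\Gamma(H,C^{\la}(H)\otimes A)$. Thus the functor for a product of groups may be computed one factor at a time.

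There is a character $\omega_H:H\to\Zp^\times$, a power of $\det(\Ad)\,|\det(\Ad)|$, with
\begin{equation}\label{eqkernel}
A^{\Rla}\simeq C_c^{\la}(H)\otimes_H(A\otimes\omega_H)[-\dim H].
\end{equation}
This is \cite[Lem.~A.2, Prop.~A.4]{LSW}. It is stated there for modules over the distribution algebra $\cD^{\la}(H)$, but both sides depend only on $\cD^{\la}(H)\otimes_HA$. For $H=G$ the character is trivial. If $V$ is locally analytic and $A^{\Rla}=0$, then $V\otimes_GA\simeq V\otimes_GC_c^{\la}(G)\otimes_GA[-d]=0$. Hence
\begin{equation}\label{eqinsens}
V\otimes_GA^{\Rla}\simeq V\otimes_GA\qquad(V\in\Rep(G),\ A\in D(G)).
\end{equation}
We also use Poincar\'e duality for compact groups and the comparison with Lie algebra cohomology \cite[\S~5]{RR22}.

Suppose $H=\exp(\fh)$ for a Lie lattice with $[\fh,\fh]\subset p^2\fh$. Put $b_i=\exp(x_i)-1$ for a basis $(x_i)$ of $\fh$. For $r\in p^{\mathbb Q}\cap(1/p,1)$, let $\cD_r(H)$ be the Smith algebra of series $\sum a_\nu b^\nu$ with $|a_\nu|r^{|\nu|}$ bounded. Let $D_r(H)$ be the Banach algebra of those with $|a_\nu|r^{|\nu|}\to0$; it is Noetherian of finite global dimension \cite{ST03}. By \cite[Cor.~4.18, Thm.~4.36]{RR22},
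\begin{equation}\label{eqDr}
A^{\Rla}\simeq\colim_{r\to1}R\uHom_H(\cD_r(H),A).
\end{equation}
In particular $C(H,X)^{\Rla}=C^{\la}(H)\otimes X$ for any solid $X$. A bounded $V\in\Rep(G)$ is \emph{admissible} if $D_r(H)\otimes_HV$ is perfect over $D_r(H)$ for one such open $H\subset G$ and all $r$. Equivalently, its cohomology is admissible in the sense of \cite{ST03}; see \cite[\S~4.2]{RR23}.

An object $V\in\Rep(G)$ is \emph{prim} if and only if it is compact and its underlying complex is nuclear. Objects of compact presentation are prim. If $V$ is prim, then so is $\DBZ(V)=R\uHom_G(V,C_c^{\la}(G))$, and $\DBZ^2(V)\simeq V$ \cite[Thm.~4.10]{LSW}. By \cite[Rem.~5.22]{LSW} and \eqref{eqinsens},
\begin{equation}\label{eqprim}
R\uHom_G(V,A)\simeq\DBZ(V)\otimes_GA[-d]\qquad(V\text{ prim},\ A\in D(G)).
\end{equation}
Finally, $\DST(V)=R\uHom_E(V,E)^{\Rla}$.

\subsection{Shapiro's lemma}
Let $P\subset G$ be parabolic, and let $\Ind_P^G:D(P)\to D(G)$ be right adjoint to restriction. A continuous section of $G\to G/P$ identifies $\Ind_P^GX$ with $C(G/P,X)$. So this functor is $t$-exact and preserves colimits.

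\begin{lemma}\label{lemShapiro}
For $V\in\Rep(G)$ and $X\in D(P)$ one has
\[V\otimes_G\Ind_P^GX\simeq V\otimes_P(X\otimes\omega_P)[\dim G/P].\]
\end{lemma}
\begin{proof}
The functor $I(X)=(\Ind_P^GX)^{\Rla}$ preserves colimits. By adjunction $I(X)=I(X^{\Rla})$. For $Y$ with trivial action we therefore get
\[I(C_c^{\la}(P)\otimes Y)=I(C_c(P,Y))=C_c(G,Y)^{\Rla}=C_c^{\la}(G)\otimes Y.\]
Apply $I$ to the bar resolution of \eqref{eqkernel} for $P$. This gives $I(X)\simeq C_c^{\la}(G)\otimes_P(X\otimes\omega_P)[-\dim P]$. We conclude by \eqref{eqinsens} and $V\otimes_GC_c^{\la}(G)\simeq V[d]$.
\end{proof}

\subsection{Families of homogeneous spaces}\label{subsecF}
We treat two growth conditions together. For a countable family $(M_i)$ of Smith lattices, let $\cF((M_i))$ be one of
\[\text{(a)}\quad\Big(\widehat{\bigoplus}_i\uHom(M_i,\cO)\Big)[1/p],\qquad\qquad\text{(b)}\quad\prod_i\uHom(M_i,X),\]
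where $X$ is a fixed solid $E$-vector space. Both are additive functors, and $\cF((M\otimes M_i))=\uHom(M,\cF((M_i)))$ for a Smith lattice $M$. For a countable disjoint union $\Omega=\bigsqcup\Omega_i$ of profinite sets, put $\cF(\Omega)=\cF((\cO[[\Omega_i]]))$. This is $C_0(\Omega,E)$ in case (a) and $C(\Omega,X)$ in case (b). Let $\cF_c(\Omega)$ be the compactly supported part.

Let $H=\exp(\fh)$ be as above. Call a subgroup \emph{saturated} if it is the exponential of a Lie subalgebra which is a direct summand of the $\Zp$-module $\fh$.

\begin{proposition}\label{proptransversal}
Let $H'=\exp(\fh')$ be saturated, and let $J_i=\exp(\fj_i)$ be countably many saturated subgroups of the same dimension. Assume $\fh'+\fj_i=\fh$ for all $i$. For $A=\cF(\bigsqcup_iH/J_i)$, the map $A^{\Rla(H)}\to A^{\Rla(H')}$ is an isomorphism.
\end{proposition}
\begin{proof}
By \eqref{eqDr} it suffices to show, for each $r$, that
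\begin{equation}\label{eqrestr}
R\uHom_H(\cD_r(H),A)\longrightarrow R\uHom_{H'}(\cD_r(H'),A)
\end{equation}
is an isomorphism. After enlarging $E$ we may assume $r=|c|$ with $c\in E$. Write $\bar\fh=\fh\otimes\cO/\varpi$. The reduction modulo $\varpi$ of the unit ball $\cD_r^\circ(H)$ is the completed symmetric algebra of $\bar\fh$, with $(\exp(x)-1)/c$ reducing to $x$; compare \cite[\S~4]{ST03}.

Let $J=\exp(\fj)$ be saturated and let $\mathfrak m$ be the maximal ideal of $\Zp[[J]]$. The $\mathfrak m$-adic graded ring is a polynomial ring on the symbols of $p$ and of $\exp(y_l)-1$, where $(y_l)$ is a basis of $\fj$. Lifting the Koszul complex of the latter symbols gives the Lazard--Serre resolution $R_\bullet(J)\to\Zp$ \cite[V.2.2]{Laz}. Its differentials agree with the Koszul matrices modulo $\mathfrak m^2$.

Since $\mathfrak m\subset c\,\cD_r^\circ(H)$, we may divide the differentials of $\cD_r^\circ(H)\otimes_JR_\bullet(J)$ by $c$. Modulo $\varpi$ the result is the Koszul complex of $(y_l)$, and this sequence is regular because $J$ is saturated. So the divided complex resolves a Smith lattice $M(H,J)$, with
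\begin{equation}\label{eqM}
M(H,J)/\varpi=\widehat{\rm Sym}(\bar\fh/\bar\fj).
\end{equation}
This resolution splits over $\cO$. The lattice $M(H,J)$ is the torsion-free quotient of the $J$-coinvariants of $\cD_r^\circ(H)$.

The resolutions $\cO[[H]]\otimes_{J_i}R_\bullet(J_i)\to\cO[[H/J_i]]$ also split over $\cO$. Applying $\cF$ resolves $A$ by representations of the form $C(H,B)$. Hence the source of \eqref{eqrestr} is $\cF((\cD_r^\circ(H)\otimes_{J_i}R_\bullet(J_i)))$. As $c$ does not depend on $i$, this is $\cF((M(H,J_i)))$ in degree $0$.

The hypothesis gives $H/J_i=H'/(H'\cap J_i)$, with $H'\cap J_i$ saturated in $H'$. So the same computation applies to the target, and \eqref{eqrestr} is induced by the maps $M(H',H'\cap J_i)\to M(H,J_i)$. By \eqref{eqM} these are isomorphisms modulo $\varpi$, hence isomorphisms.
\end{proof}

\section{Jacquet modules and slopes}\label{secJ}
In this section, we define tempered representations, show that unitary representations are tempered, and compare $J^\dagger_P$ with $N$-homology.

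Fix a maximal split torus $S$ of $G$ and a set $\Delta$ of simple relative roots. Let $K^+$ be the stabilizer of a special vertex in the apartment of $S$ \cite{Tits}. Let $\fk$ be the Lie lattice attached to this vertex, multiplied by a large power of $p$. It is graded by the weights of $S$, it satisfies $[\fk,\fk]\subset p^2\fk$, and $K=\exp(\fk)$ is an open normal subgroup of $K^+$. For a subgroup $H\subset G$ we write $H^+=H\cap K^+$ and $H_0=H\cap K$. For a Lie subalgebra, the subscript $0$ denotes intersection with $\fk$.

For $\alpha\in\Delta$, let $P=MN$ be the standard maximal parabolic subgroup with $\alpha$ occurring in $N$. Let $\bar P=M\bar N$ be its opposite and put $e=\dim N$. Then $K=\bar N_0M_0N_0$. Choose a cocharacter $\lambda$ of $S$ which is positive on $\alpha$ and orthogonal to the other simple roots. Put $z=\lambda(p)$, a central element of $M$.

\subsection{Slopes}
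\begin{definition}
Let $c\in\mathbb Z$ and $w=p^{-c}z$. A complex $Y$ of solid $E[z]$-modules has \emph{slopes $\geq c$} if $(E\langle w\rangle/E[w])\otimes_{E[w]}Y=0$.
\end{definition}

\begin{lemma}\label{lemslopes}
\begin{enumerate}
\item If $Y^\circ$ is a bounded above $p$-complete complex of $\cO[w]$-modules, then $Y^\circ[1/p]$ has slopes $\geq c$.
\item Having slopes $\geq c$ is equivalent to underlying an $E\langle w\rangle$-module. It is preserved by shifts and colimits, in particular by inverting $z$.
\item If $Y$ and $Y'$ have slopes $\geq c$ and $\geq c'$, then $Y\otimes Y'$ with the diagonal action has slopes $\geq c+c'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $\cO\langle w\rangle\otimes_{\cO[w]}Y^\circ$ is the cone of an endomorphism of $\cO\langle w\rangle\otimes_\cO Y^\circ$, so it is $p$-complete. The map to it from $Y^\circ$ is an isomorphism modulo $p$, which proves (1). In particular $E\langle w\rangle$ is an idempotent $E[w]$-algebra, which gives (2). For (3), the tensor product is a module over $E\langle w,w'\rangle$.
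\end{proof}

\subsection{The analytic Jacquet module}
Let $\bN_0$ be the affinoid group given by the unit polydisc of $\fn_0$ in exponential coordinates. The groups $\bN_k=z^{-k}\bN_0z^k$ exhaust the analytification of $N$. Put $N_k=\bN_k(\Qp)$. Let $\cD(\bN_k)$ be the Smith algebra dual to the rigid functions on $\bN_k$, and set
\[\cD_N=\colim_k\cD(\bN_k).\]
The group $M$ acts on $\cD_N$ by conjugation. The crossed product $\cD_P=\cD_N\otimes E_\square[M]$ is an $E_\square[P]$-algebra.

The unit ball $\cD(\bN_k)^\circ$ is a product, over $j\geq0$, of finite free modules of $\lambda$-weight $j$, on which $z$ acts by $p^j$. Let $I_c\subset\cD_N$ be the ideal of weights $\geq c$. By Lemma~\ref{lemslopes} it has slopes $\geq c$. In particular $\cD_N$ has slopes $\geq0$.

\begin{definition}
For $V\in\Rep(G)$ put
\[J_P^\dagger(V)=\cD_P\otimes_{E_\square[P]}V=\cD_N\otimes_NV\in D(\cD_P).\]
We call $V$ \emph{tempered} if $J_P^\dagger(V)$ has slopes $\geq0$ for all $\alpha\in\Delta$, and \emph{cuspidal} if $J_P^\dagger(V)=0$ for all $\alpha\in\Delta$.
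\end{definition}

Both classes are closed under shifts, colimits, and tensoring with complexes with trivial action.

\begin{example}\label{exlalg}
For $\pi$ smooth and $W$ algebraic, the Poincar\'e lemma on affine space gives $J_P^\dagger(\pi\otimes W)=\pi_N\otimes W$. So $\pi\otimes W$ is cuspidal if $\pi$ is supercuspidal.
\end{example}

\begin{lemma}\label{lemHecke}
There is an inductive system of representations $\cE_h=\cInd_K^G\cA_h$, with compatible $G$-endomorphisms $U$, with the following properties.
\begin{enumerate}
\item $\cA_h$ is a locally analytic Smith representation. It has a $K$-stable lattice $\cA_h^\circ$ such that $U$ preserves $\cE_h^\circ=\cInd_K^G\cA_h^\circ$.
\item For $V\in\Rep(G)$ one has $J_P^\dagger(V)[d-e]\simeq\colim_h(\cE_h\otimes_GV)[U^{-1}]$, with $z$ acting as $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eqkernel} it suffices to compute $J_P^\dagger(C_c^{\la}(G))$ for left translations, compatibly with right translations. It is the colimit of $\cD(\bN_k)\otimes_{N_k}C_c^{\la}(G)$, and $z^k$ identifies the $k$th term with the $0$th. By \eqref{eqkernel} and Poincar\'e duality for $N_0$, the $0$th term is $\cE[e]$, where
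\[\cE=(\cD(\bN_0)\otimes C_c^{\la}(G))^{N_0}.\]
We view $\cE$ as a space of functions $f:G\to\cD(\bN_0)$ with $f(ng)=n\cdot f(g)$. Corestriction in top homology is the trace on invariants. So $J_P^\dagger(C_c^{\la}(G))=\cE[U^{-1}][e]$, where, up to a factor in $\Zp^\times$,
\[(Uf)(g)=\sum_{n\in N_0/zN_0z^{-1}}n\cdot z\cdot f(z^{-1}n^{-1}g).\]

Let $\cE_h^\circ$ consist of those $f$ such that, for every $g$, the function $x\mapsto f(\exp(p^hx)g)$ on $p\fk$ is a power series in the coordinates of $\fk$ with coefficients in $\cD(\bN_0)^\circ$. Let $\cA_h^\circ$ be the part supported on $K$. Its elements are determined by finitely many such series, so it is a Smith lattice. We have $\cE_h^\circ=\cInd_K^G\cA_h^\circ$ and $\cE=\colim_h\cE_h^\circ[1/p]$.

It remains to see that $U$ preserves $\cE_h^\circ$ for large $h$. For $n\in N_0$, write $n^{-1}\exp(p^hx)n=\exp(p^hx')\exp(p^hx'')$. Here $x'\in\fn_0$ and $x''\in\bar\fp_0$ are integral power series in $x$ without constant term. Then
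\[f(z^{-1}n^{-1}\exp(p^hx)g)=\exp(p^h\Ad(z^{-1})x')\cdot f\big(\exp(p^h\Ad(z^{-1})x'')z^{-1}n^{-1}g\big).\]
The map $\Ad(z^{-1})$ preserves $\bar\fp_0$, and $p^h\Ad(z^{-1})\fn_0\subset p\fn_0$ for large $h$. So this is an integral power series in $x$. Finally, $n$ and $z$ preserve $\cD(\bN_0)^\circ$.
\end{proof}

\begin{proposition}\label{propnec}
Let $\Pi$ be a bounded $p$-complete complex of $\cO_\square[G]$-modules. Then $\Pi[1/p]^{\Rla}$ is tempered.
\end{proposition}
\begin{proof}
By \eqref{eqinsens}, $\cE_h\otimes_G\Pi[1/p]^{\Rla}=(\cE_h^\circ\otimes_G\Pi)[1/p]$. The complex of $\cO[U]$-modules $\cE_h^\circ\otimes_G\Pi=\cA_h^\circ\otimes_K\Pi$ is bounded above. It is $p$-complete because $\cO$ has a finite free resolution over $\cO[[K]]$. Apply Lemmas~\ref{lemslopes} and~\ref{lemHecke}.
\end{proof}

\subsection{Comparison with $N$-homology}
\begin{proposition}\label{propcompare}
Let $V\in\Rep(G)$ and $J=J_P^\dagger(V)$.
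\begin{enumerate}
\item $J$ has slopes $\geq0$ if and only if $H_\bullet(N,V)$ has slopes $\geq0$ and $J$ has slopes $\geq-c$ for some $c\geq 0$.
\item If $V$ is compact and admissible, then $J$ has slopes $\geq-c$ for some $c$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Suppose $J$ has slopes $\geq-c$. By the bar resolution and Lemma~\ref{lemslopes}, $H_\bullet(N,V)=E\otimes_{\cD_N}J$ has slopes $\geq-c$, and $I_c\otimes_{\cD_N}J$ has slopes $\geq0$. The first assertion, for $c=0$, gives one implication. For the other, $(\cD_N/I_c)\otimes_{\cD_N}J$ is a finite extension of copies of $H_\bullet(N,V)$ on which $z$ is multiplied by powers $p^j$, $j\geq0$. So it has slopes $\geq0$, and therefore so does $J$.

(2) Put $R=E[z^{\pm1}]$. Call an $R$-complex \emph{good} if it lies in the localizing subcategory generated by complexes with slopes bounded below.

First, $J$ is good. Indeed, $\cA_h$ is a module over some $D_r(K)$ \cite[Lem.~4.8]{LSW}. So
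\[\cE_h\otimes_GV=\cA_h\otimes_{D_r(K)}(D_r(K)\otimes_KV)\]
is represented by a bounded complex of Smith spaces, and $U$ by a chain map. A multiple of $U$ preserves a lattice in each term, so the slopes are bounded below. Now use Lemma~\ref{lemHecke}.

The functor $Y\mapsto\cD_P\otimes_RY=\cD_N\otimes(E_\square[M]\otimes_RY)$ preserves each lower bound on slopes, hence preserves goodness. By the bar resolution over $R$, $J$ lies in the localizing subcategory of $D(\cD_P)$ generated by the $\cD_P\otimes_RY$ with $Y$ of slopes bounded below. Such a $Y$ is a module over $B_c=\cO[[p^cz]][1/p,1/z]$ for some $c$. So we may restrict to $Y=B_c\otimes W$ with $W$ Smith.

These $Y$ are compact over $R$, because a Smith space with an endomorphism is compact over $E[z]$. The objects $\cD_P\otimes_RY$ are thus compact, with slopes bounded below. The object $J$ is compact too, since the right adjoint $(\Ind_P^G-)^{\Rla}$ of $J_P^\dagger$ preserves colimits. Hence $J$ is a retract of a finite extension of shifts of these objects.
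\end{proof}

\section{Functions near infinity}\label{secinfty}
In this section, we prove the vanishing theorem for germs at infinity.

\subsection{Sectors}
Let $Z$ be the centralizer of $S$. Let $\nu:Z\to X_*(S)_{\mathbb R}$ be given by $|\chi(y)|=p^{\langle\chi,\nu(y)\rangle}$ for rational characters $\chi$ of $Z$. Every $g\in G$ lies in $K^+yK^+$ for some $y\in Z$ with $\nu(y)$ dominant. The vector $\nu(y)$ is the vector distance from our vertex to its translate by $g$ \cite{Tits}. Put $\alpha(g)=\langle\alpha,\nu(y)\rangle$. Multiplying $g$ by elements of a compact set changes $\alpha(g)$ by a bounded amount. A subset of $G$ is relatively compact if and only if all $\alpha\in\Delta$ are bounded on it.

Fix $\alpha$ and $P$. For $n\geq0$, let $Z_n$ be the set of $y\in Z$ with $\nu(y)$ dominant and $\alpha(y)\geq n$. Set
\[G_n=K^+Z_nK^+,\qquad\Lambda_n=M^+Z_nM^+\subset M,\qquad\Omega_n=K^+\Lambda_nK.\]
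As $Z/S$ is compact, there is a constant $C$ such that
\begin{equation}\label{eqcontract}
\|\Ad(m)|_{\bar\fn}\|\leq Cp^{-n},\qquad\|\Ad(m^{-1})|_{\fn}\|\leq Cp^{-n}\qquad(m\in\Lambda_n).
\end{equation}

\begin{lemma}\label{lemsector}
For all large $n$ the following hold.
\begin{enumerate}
\item $\Omega_n=K^+\Lambda_nN_0$ and $\Omega_n\cap P=\Lambda_nN_0$.
\item $G_n$ is the disjoint union of the sets $\Omega_nk$, for $k\in\bar P^+K\backslash K^+$.
\item For every compact $B\subset G$ there is $n'$ with $B\Omega_{n'}\subset\Omega_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eqcontract}, $m\bar N^+m^{-1}\subset K$ and $m^{-1}N^+m\subset N_0$ for $m\in\Lambda_n$. Together with $K=\bar N_0M_0N_0$ and $P^+=N^+M^+$, this gives (1). It also gives $\Omega_n=K^+Z_n\bar P^+K$.

Parts (2) and (3) now follow from this claim. Suppose
\[k_1yk_2=xk_1'y'k_2',\qquad x\in B,\quad k_i,k_i'\in K^+,\quad y,y'\in Z_n.\]
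If $n$ is large in terms of $B$, then $k_2\in\bar P^+Kk_2'$.

To prove it, let $W\subset\bigwedge^e{\rm Lie}\,G$ be the subrepresentation generated by the line $\ell=\bigwedge^e\fn$. Then $W=\ell\oplus\bar\fn W$; let $q$ be the projection onto $\ell$. By \eqref{eqcontract}, the image of $Z_n$ in $\mathbb P({\rm End}\,W)$ converges to $[q]$. The stabilizer of $\ker q$ contains $\bar P$. It is not $G$, which has no nontrivial algebraic characters, so it equals $\bar P$.

If the claim failed for arbitrarily large $n$, a convergent subsequence would give $[k_1qk_2]=[xk_1'qk_2']$ with $k_2\notin\bar P^+Kk_2'$. Comparing kernels gives $k_2\in\bar P^+k_2'$, a contradiction.
\end{proof}

\subsection{The vanishing theorem}
Let $\cF$ be as in \S~\ref{subsecF}. Below, the tensor product with $V$ uses left translations.

\begin{theorem}\label{thmvanish}
Let $V\in\Rep(G)$. Assume that $V$ is tempered in case (a), and cuspidal in case (b). Then
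\[V\otimes_G(\cF(G)/\cF_c(G))^{\Rla(G\times G)}=0.\]
\end{theorem}
\begin{proof}
\emph{Step 1: reduction to one sector.} Write $\Delta=\{\alpha_1,\dots,\alpha_l\}$ and put
\[F_j=\colim_b\cF(\{g:\alpha_i(g)<b\text{ for all }i\leq j\}).\]
These are $G\times G$-submodules of $\cF(G)$, with $F_0=\cF(G)$ and $F_l=\cF_c(G)$. It suffices to treat $F_{j-1}/F_j$.

Take $\alpha=\alpha_j$. Let a superscript $b$ denote the subset on which $\alpha_i<b$ for all $i<j$. Then $F_{j-1}/F_j=\colim_{b,n}\cF(G_n^b)$, with extension by zero in $b$ and restriction in $n$. By Lemma~\ref{lemsector}(2) and (3), as a $G\times K$-module this is a finite direct sum of right $K^+$-translates of
\[\cQ=\colim_{b,n}\cF(\Omega_n^b).\]
As $K^+$ normalizes $K$, it remains to show that $V\otimes_G\cQ^{\Rla(G\times K)}=0$.

\emph{Step 2: analyticity along $\bar N$ is automatic.} Every $K\times K$-orbit in $\Omega_n^b$ contains an element $g=km$ with $k\in K^+$ and $m\in\Lambda_n$. The stabilizer of $g$ is the exponential of
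\[\fj=\{(\Ad(g)x,x):x\in{\rm Lie}\,G\}\cap(\fk\oplus\fk),\]
so it is saturated of dimension $d$. For large $n$, the second projection of $\fj$ contains $\bar\fn_0$ by \eqref{eqcontract}. Thus $\fj+(\fk\oplus\fp_0)=\fk\oplus\fk$. Proposition~\ref{proptransversal} and passage to the colimit give
\begin{equation}\label{eqstep2}
\cQ^{\Rla(G\times K)}\simeq\cQ^{\Rla(G\times P_0)}.
\end{equation}

\emph{Step 3: restriction to $P$.} By Lemma~\ref{lemsector}, restricting functions to $P$ defines a $P\times P_0$-equivariant map
\[\cQ\longrightarrow\cX:=\colim_{b,n}\cF(\Lambda_n^bN_0).\]
Since $G=K^+P$, there is a compact $\Theta\subset K^+$ such that multiplication $\Theta\times P\to G$ is a homeomorphism. It identifies $\Theta\times\Lambda_n^bN_0$ with $\Omega_n^b$. So the adjoint map $\cQ\to\Ind_P^G\cX$ is an isomorphism.

By \eqref{eqDr}, $\Ind_P^G$ commutes with $\Rla(P_0)$. Hence \eqref{eqstep2}, \eqref{eqinsens} and Lemma~\ref{lemShapiro} give
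\[V\otimes_G\cQ^{\Rla(G\times K)}\simeq A^{\Rla(P_0)}[e],\qquad A:=V\otimes_P(\cX\otimes\omega_P).\]
As an $N_0$-module, $C^{\la}(P_0)=C^{\la}(N_0)\otimes C^{\la}(M_0)$. By Hochschild--Serre for $N_0\subset P_0$, it is therefore enough to show that $A^{\Rla(N_0)}=0$. Put $\cY=\cX^{\Rla(N_0)}$. Since $Nz^{\mathbb Z}$ is closed and normal in $P$, we are reduced to
\begin{equation}\label{eqgoal}
V\otimes_{Nz^{\mathbb Z}}(\cY\otimes\omega_P)=0.
\end{equation}

\emph{Step 4: the action of $N$ on $\cY$ extends to $\cD_N$.} We have $\cF(\Lambda_n^bN_0)=C(N_0,\cF(\Lambda_n^b))$. So $\cY$ lies in degree $0$, and
\[\cY=C^{\la}(N_0)\otimes\colim_{b,n}\cF(\Lambda_n^b)=\colim_{h,b,n}\uHom(\cD^h,\cF(\Lambda_n^b)).\]
Here $\cD^h$ is dual to the functions on $N_0$ which are analytic on the cosets of $\exp(p^h\fn_0)$.

Fix $h$ and $k$. By \eqref{eqcontract}, for large $n$ and every $m\in\Lambda_n$, conjugation by $m^{-1}$ maps $\bN_k$ into the affinoid group of $p^h\fn_0$. It therefore induces algebra maps $\cD(\bN_k)^\circ\to\cD^{h,\circ}$, depending continuously on $m$. For each compact open $B\subset\Lambda_n^b$, let $\mu\in\cD(\bN_k)^\circ$ act on $\cO[[B]]\otimes\cD^{h,\circ}$ by
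\[m\otimes\xi\longmapsto m\otimes(m^{-1}\mu m)\xi.\]
Applying $\cF$ and the antipode gives an action of $\cD(\bN_k)$ on $\uHom(\cD^h,\cF(\Lambda_n^b))$. It extends the action of $N_k$, since $umv=m(m^{-1}um)v$. These actions are compatible with the transition maps and with $z$. Thus $\cY$ is a $z$-equivariant $\cD_N$-module, and
\[V\otimes_N\cY\simeq J_P^\dagger(V)\otimes_{\cD_N}\cY.\]
As $\omega_P$ is trivial on $N$, this proves \eqref{eqgoal} when $V$ is cuspidal.

\emph{Step 5: the action of $z$.} Suppose we are in case (a) and $V$ is tempered. Put $t=z^{-1}$ and $a=\langle\alpha,\lambda\rangle$. Then $t\Lambda_n^b=\Lambda_{n+a}^b$. For a fixed $n$ we get $\Lambda_n^b=\bigsqcup_{s\geq0}t^s\Sigma^b$, where $\Sigma^b=\Lambda_n^b\setminus\Lambda_{n+a}^b$. Hence, $z$-equivariantly,
\[\cY\simeq\cY'\otimes(E\langle t\rangle/E[t]),\qquad\cY'=C^{\la}(N_0)\otimes\colim_bC_0(\Sigma^b),\]
with trivial action on $\cY'$. By the bar resolution over $\cD_N$, the left side of \eqref{eqgoal} is a colimit of the complexes
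\[\cY'\otimes\Big((E\langle z\rangle/E[z])\otimes_{E[z]}\big(J_P^\dagger(V)\otimes\cD_N^{\otimes s}\otimes\omega_P\big)\Big),\qquad s\geq0.\]
The last factor has slopes $\geq0$ by Lemma~\ref{lemslopes}, so all these complexes vanish.
\end{proof}

\section{Derived unitary completions}\label{seccompl}
In this section, we prove Theorems~\ref{introA} and~\ref{introB}.

\subsection{The tempered envelope}
Put $\cS=C_0(G)^{\Rla(G\times G)}$. For $V\in\Rep(G)$, let $\bT(V)=V\otimes_G\cS[-d]$, with $G$ acting by right translations. The map $C_c^{\la}(G)\to\cS$ and \eqref{eqkernel} give a natural map $\eta_V:V\to\bT(V)$.

\begin{proposition}\label{propT}
The object $\bT(V)$ is tempered, and $\eta_V$ is an isomorphism if and only if $V$ is tempered. The functor $\bT$ is left adjoint to the inclusion of the tempered objects, with unit $\eta$.
\end{proposition}
\begin{proof}
By \eqref{eqinsens}, in the definition of $\bT$ we may replace $\cS$ by $C_0(G)^{\Rla}$, taken for right translations only. This is tempered by Proposition~\ref{propnec}. The bar resolution writes $\bT(V)$ as a colimit of its tensor products with complexes with trivial action. So $\bT(V)$ is tempered. If $V$ is tempered, then $\eta_V$ is an isomorphism by Theorem~\ref{thmvanish}. In particular $\eta_{\bT(V)}$ is always an isomorphism.

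The object $\cS=\bT(C_c^{\la}(G))$ is tempered for right translations. Applying $g\mapsto g^{-1}$, it is also tempered for left translations, and Theorem~\ref{thmvanish} with the sides exchanged gives $(\cS/C_c^{\la}(G))\otimes_G\cS=0$. Hence $\bT(\eta_V)$ is an isomorphism too. A functor with a natural map $\eta$ from the identity such that $\eta\bT$ and $\bT\eta$ are isomorphisms is left adjoint to the inclusion of its essential image.
\end{proof}

\subsection{Completion}
\begin{definition}\label{defU}
A \emph{unitary complex} is a bounded $p$-complete $\Pi\in D(\cO_\square[G])$ such that $\Pi/p$ has discrete cohomology. Let $\cU(G)\subset D(\cO_\square[G])_{\mathbb Q}$ be the full subcategory of retracts of unitary complexes. For $\Pi\in\cU(G)$, write $\Pi^{\Rla}$ for $\Pi[1/p]^{\Rla}$.
\end{definition}

A bounded complex of unitary Banach representations defines a unitary complex, by taking suitably scaled unit balls.

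\begin{proposition}\label{propcompletion}
Let $V$ be prim. The functor $\Pi\mapsto R\Hom_G(V,\Pi^{\Rla})$ on $\cU(G)$ is corepresented by an object $\widehat V$, which is a retract of a bounded complex of unitary Banach representations. The map $V\to\widehat V^{\Rla}$ induces an isomorphism $\bT(V)\simeq\widehat V^{\Rla}$.
\end{proposition}
\begin{proof}
The heart of $\Rep(G)$ is generated by the compact objects $\cInd_K^GW$, with $W$ a locally analytic Smith representation \cite[Lem.~4.9]{LSW}. Resolve $V$ by direct sums of them, and write the resolution as the union of its finite subcomplexes. By compactness, $V$ is a retract of a bounded complex $C$ of such representations.

Replace each $W$ by its associated Banach representation $W^B$, which is locally analytic \cite[Lem.~4.8]{LSW}. This gives a complex $C^B$ with a map $C^B\to C$. The map $V\to C$ lifts to $C^B$. Indeed, $W^B\to W$ is the trace-class approximation of $W$ \cite[\S~2.4]{LSW}, so every map from a nuclear complex to the cone of $C^B\to C$ vanishes. This applies to the terms $\cD^{\la}(G)^{\otimes s}\otimes V$ coming from the bar resolution.

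Choose stable lattices so that $C^B\to C$ comes from a map $C^{B,\circ}\to C^\circ$ of complexes of compactly induced lattices. The complex $C^\circ$ is compact in $D(\cO_\square[G])$, because $\cO$ is perfect over $\cO[[K]]$. Therefore
\[R\Hom(C^\circ,A)[1/p]\simeq R\Hom_G(C,A[1/p])\qquad(A\in D(\cO_\square[G])).\]
So $V$ lifts to a retract $V^\circ$ of $C^\circ$ in $D(\cO_\square[G])_{\mathbb Q}$, with the same property. By that property, the lift $V\to C^B$ exhibits $V^\circ$ as a retract of $C^{B,\circ}$ as well. Let $\widehat V$ be the $p$-completion of $V^\circ$. It is a retract of the termwise completion of $C^{B,\circ}$, and it corepresents the functor.

The object $\widehat V^{\Rla}$ is tempered by Proposition~\ref{propnec}. It remains to see that $\bT$ inverts $V\to\widehat V^{\Rla}$. This arrow is a retract of a finite extension of shifts of the arrows
\[\cInd_K^GW\longrightarrow\big(\widehat{\cInd_K^GW}\big)^{\Rla},\]
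with $W$ a locally analytic Banach representation and the completion taken for the supremum norm. By Poincar\'e duality,
\[(\cInd_K^GW)\otimes_GC_0(G)[-d]\simeq R\Gamma(K,C_0(G,W))\simeq\widehat{\cInd_K^GW},\]
compatibly with the same formula for $C_c(G)$ and $\cInd_K^GW$. So these arrows are isomorphic to $\eta_{\cInd_K^GW}$, which $\bT$ inverts.
\end{proof}

\begin{theorem}\label{thmmain}
For prim $V$, the following are equivalent:
\begin{enumerate}
\item $V$ is tempered;
\item $V\to\widehat V^{\Rla}$ is an isomorphism;
\item $V\simeq\Pi^{\Rla}$ for some $\Pi\in\cU(G)$.
\end{enumerate}
They imply that $R\Hom_G(V',V)\simeq R\Hom_{\cU(G)}(\widehat{V'},\widehat V)$ for every prim $V'$. If $V$ is also admissible, they hold if and only if $H_\bullet(N,V)$ has slopes $\geq0$ for every maximal parabolic subgroup $P=MN$.
\end{theorem}
\begin{proof}
Propositions~\ref{propT} and~\ref{propcompletion} show that (1) implies (2). Clearly (2) implies (3), and (3) implies (1) by Proposition~\ref{propnec}. Under (2),
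\[R\Hom_{\cU(G)}(\widehat{V'},\widehat V)\simeq R\Hom_G(V',\widehat V^{\Rla})\simeq R\Hom_G(V',V).\]
The last assertion is Proposition~\ref{propcompare}.
\end{proof}

\subsection{Application to the categorical correspondence}
Let $\mathrm{Sm}(G)$ be the category of smooth representations of $G$ on torsion $\cO$-modules.

\begin{corollary}\label{corLLC}
The functor $V\mapsto\widehat V\otimes_\cO E/\cO$ embeds the tempered prim objects of $\Rep(G)$ fully faithfully into $D^b(\mathrm{Sm}(G))_{\mathbb Q}$. For $G=\PGL_2(\Qp)$ and $p\geq5$, they embed fully faithfully into $({\rm Ind}\,D^b_{\rm coh}(\mathfrak X))_{\mathbb Q}$.
\end{corollary}
\begin{proof}
Tensoring with $E/\cO$ is fully faithful on $p$-complete complexes. It takes unitary complexes to bounded complexes with cohomology in $\mathrm{Sm}(G)$. So the first assertion follows from Theorem~\ref{thmmain} once we know that $D^b(\mathrm{Sm}(G))\to D(\cO_\square[G])$ is fully faithful.

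An injective $I\in\mathrm{Sm}(G)$ is divisible, and it is acyclic for every compact open subgroup $H$. Thus the higher solid extension groups from $\cInd_H^G\cO/p^n$ to $I$ vanish. Every object of $\mathrm{Sm}(G)$ has a left resolution by sums of these representations, so the same vanishing holds for it. This proves full faithfulness.

For the second assertion, compose with the $\cO$-linear fully faithful functor $D(\mathrm{Sm}(G))\to{\rm Ind}\,D^b_{\rm coh}(\mathfrak X)$ of \cite[\S~1.1]{DEG}, for trivial central character.
\end{proof}

\section{Dualities of cuspidal representations}\label{seccusp}
In this section, we prove Theorem~\ref{introC} and apply it to the Drinfeld tower.

\subsection{Admissibility and Serre duality}
Call a complex over a solid algebra $A$ \emph{pseudo-compact} if it is represented by a bounded above complex of modules $A\otimes W$ with $W$ Smith. A bounded above complex $C$ of solid $E$-spaces is pseudo-compact if and only if the functors $\Ext^i(C,-)$ commute with filtered colimits of solid vector spaces. We need the following form of the usual Fredholm argument; compare \cite[Lecture~IX]{CS}.

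\begin{lemma}\label{lemFredholm}
Let $A=D_r(K)$. A bounded pseudo-compact complex $C$ over $A$ which is nuclear over $E$ is perfect.
\end{lemma}
\begin{proof}
Suppose $C$ lies in degrees $\leq0$. Choose $q:A\otimes W\to C$ surjective on $H^0$, with $W$ Smith. By nuclearity, $q|_W$ comes from a class in $H^0((W^\vee\otimes C)(*))$. This class lifts to $(W^\vee\otimes A\otimes W)(*)$. The lift defines an $A$-linear endomorphism $f$ of $A\otimes W$ with $qf=q$ on $H^0$.

Tensor products of the unit balls are $p$-complete. So we can write $f=f_0+f_1$, where $f_0$ factors through some $A^n$ and $f_1$ maps $A^\circ\otimes W^\circ$ into $p(A^\circ\otimes W^\circ)$. Then $1-f_1$ is invertible, and $qf_0=q(1-f_1)$ is surjective on $H^0$.

We have found a map $A^n\to C$ whose cone lies in degrees $\leq-1$ and satisfies the same hypotheses. Iterating, $C$ is represented by a bounded above complex of finite free modules. As $C$ is bounded and $A$ is Noetherian of finite global dimension, $C$ is perfect.
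\end{proof}

\begin{theorem}\label{thmcusp}
Let $V$ be prim and cuspidal.
\begin{enumerate}
\item $\DBZ(V)$ is cuspidal, and $\DBZ(V)\simeq\DST(V)$.
\item $V$ is admissible.
\item For every $W\in\Rep(G)$ there is a natural isomorphism
\[R\uHom_E(R\uHom_G(V,W),E)\simeq R\uHom_G(W,V)[d].\]
The complexes $R\uHom_G(V,W)$ and $R\uHom_G(W,V)$ are perfect if $W$ is prim or admissible.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Put $V'=\DBZ(V)$ and $Y=J_P^\dagger(V')$. Adjunction, \eqref{eqprim} and Lemma~\ref{lemShapiro} give
\[R\uHom_{\cD_P}(Y,Y)\simeq R\uHom_G(V',\Ind_P^GY)\simeq V\otimes_P(Y\otimes\omega_P)[e-d].\]
This vanishes, since $V\otimes_NY=J_P^\dagger(V)\otimes_{\cD_N}Y=0$. So $Y=0$, and $V'$ is cuspidal.

Let $X$ be a solid vector space. By Theorem~\ref{thmvanish} for $V'$ and \eqref{eqprim},
\[R\uHom_G(V,C_c(G,X))^{\Rla}\simeq R\uHom_G(V,C(G,X))^{\Rla}.\]
The left side is $V'\otimes X$, and $C(G,X)$ is coinduced from the trivial group. Thus, naturally in $X$,
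\begin{equation}\label{eqsuave}
V'\otimes X\simeq R\uHom_E(V,X)^{\Rla}.
\end{equation}
Take $X=E$.

(2) For $r<s<1$ put $C_s=\cD_s(K)\otimes_KV$. By \eqref{eqsuave},
\[R\Hom_E(C_s,X)\simeq R\Hom_K(\cD_s(K),V'\otimes X).\]
This commutes with filtered colimits in $X$, because $\cD_s(K)$ is compact in $\Rep(K)$ \cite[Lem.~4.9]{LSW}. So $C_s$ is pseudo-compact over $E$. By the bar resolution,
\[D_r(K)\otimes_KV=D_r(K)\otimes_{\cD_s(K)}C_s\]
is pseudo-compact over $D_r(K)$. It is bounded and nuclear, being a finite extension of shifts of $D_r(K)\otimes V$. Apply Lemma~\ref{lemFredholm}.

(3) By \eqref{eqprim}, the left side is
\[R\uHom_E(V'\otimes_GW,E)[d]\simeq R\uHom_G(W,\DST(V'))[d],\]
and $\DST(V')\simeq\DBZ(V')\simeq V$ by (1).

For the last assertion, $V'$ is both prim and admissible. So it suffices to show that $A\otimes_GB$ is perfect for $A$ prim and $B$ admissible; compare \cite[Thm.~1.4]{LSW}. It is nuclear by the bar resolution over $\cD^{\la}(G)$. It is compact when $A$ is compactly induced from a Smith representation, as in the proof of Proposition~\ref{propcompare}(2), and hence for every compact $A$. A compact nuclear complex over $E$ is perfect.
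\end{proof}

\subsection{Application to the Drinfeld tower}\label{subsecDr}
Let $G=\PGL_2(L)$, and assume that $E$ contains the Galois closure of $L$. Let $D_L$ be the quaternion division algebra over $L$, and let $\tau$ be an absolutely irreducible smooth representation of $D_L^\times/L^\times$ of dimension greater than one. It defines an equivariant bundle $\mathcal V_\tau$ with connection on the Drinfeld half plane $\Omega_{\rm Dr}$ \cite[\S~3.4]{LSW}. Put
\[\widetilde\pi=H^1_c(\Omega_{\rm Dr},\mathcal V_\tau),\qquad\pi_c=H^1_c(\Omega_{\rm Dr},\mathcal V_\tau\otimes\Omega^1).\]
By \cite[Thm.~0.4]{CDN} and Serre duality, $\nabla:\widetilde\pi\to\pi_c$ is surjective and its kernel is a smooth supercuspidal representation.

\begin{corollary}\label{corDr}
Let $V,W$ lie in the thick subcategory of $\Rep(G)$ generated by $\widetilde\pi$ and $\pi_c$. Then $V$ is cuspidal and $V\simeq\widehat V^{\Rla}$. Moreover,
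\[\Ext^i_{\cU(G)}(\widehat V,\widehat W)\simeq\Ext^i_G(V,W)\simeq\Ext_G^{3[L:\Qp]-i}(W,V)^\vee,\]
and these spaces are finite-dimensional.
\end{corollary}
\begin{proof}
Both generators are of compact presentation \cite[Prop.~4.7]{LSW}, and $\ker\nabla$ is cuspidal by Example~\ref{exlalg}. By Theorems~\ref{thmmain} and~\ref{thmcusp}, it suffices to show that $J_P^\dagger(\widetilde\pi)=0$.

This complex is obtained by taking smooth $N$-coinvariants of $H_\bullet(\fn,\cD_N\otimes\widetilde\pi)$. Over $E$, the analytification of $N$ is a product of affine lines indexed by the embeddings of $L$. For embeddings other than the inclusion, the corresponding line in $\fn\otimes E$ acts trivially on $\widetilde\pi$. The Poincar\'e lemma removes those factors of $\cD_N$. We are left with the homology of one vector field on $\cD\otimes\widetilde\pi$, where $\cD$ is dual to the entire functions on $\mathbb A^1$.

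The space $\cD\otimes\widetilde\pi$ is dual to the sections of $\mathcal V_\tau^\vee\otimes\Omega^1$ on $\mathbb A^1\times\Omega_{\rm Dr}$, and $N$ translates both coordinates. The automorphism $(u,x)\mapsto(u-x,x)$ makes the action on the first coordinate trivial. The vector field acts on $\widetilde\pi$ through $\nabla$, so the homology is $\cD\otimes\ker\nabla$, with $N$ acting trivially on $\cD$. Its $N$-coinvariants vanish because $\ker\nabla$ is supercuspidal.
\end{proof}

\begin{remark}
Theorem~\ref{thmcusp} also recovers the admissibility of $\widetilde\pi$ and $\pi_c$, which is due to Dospinescu--Le Bras \cite{DLB} for $L=\Qp$ and to Qiu--Su \cite{QS} in general.
\end{remark}

\end{document}
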